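\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ind}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\mathbf x}
\newcommand{\bS}{\mathbf S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\sm}{\mathsf m}
\newcommand{\cc}{\mathfrak c}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
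\DeclareMathOperator{\cov}{Cov}

\title[Free energy of directed polymers in dimension $1+2$]
{Universal asymptotics for the free energy of directed polymers in dimension $1+2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free energy of the directed polymer in dimension $1+2$ satisfies
$p(\gb)=-\cc\, e^{-\pi/\sigma^2(\gb)}\big(1+O(e^{-a/\gb^2})\big)$ as $\gb\to0$, for some $a>0$.
Here $\sigma^2(\gb)$ is the variance of the normalized weight of a site, and $\cc>0$ does not depend on the law of the environment. We obtain an estimate of the same precision for the growth rate of every positive moment of the partition function. This proves two conjectures of Berger and Nakajima, with an exponentially small relative error. The constants are identified as Lyapunov exponents of the critical Stochastic Heat Flow.
\end{abstract}

\maketitle

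\section{Introduction}

\subsection{The model}

Let $S$ be the simple random walk on $\Z^2$. Its law is $P_x$ when it starts from $x$, and we set $P=P_0$ and $q_n(x)=P(S_n=x)$. The environment is an i.i.d.\ family $(\go_{i,x})_{i\in\N,\,x\in\Z^2}$ with law $Q$. The letters $P$ and $Q$ also stand for the expectations. Our only assumption is that, for some $\gb_*>0$,
\begin{equation}\label{hyp}
Q\go_{1,0}=0,\qquad Q\go_{1,0}^2=1,\qquad
\gl(\gb):=\log Qe^{\gb\go_{1,0}}<\infty\quad\text{for }0\le\gb\le\gb_* .
\end{equation}
With $X_{i,x}:=\exp(\gb\go_{i,x}-\gl(\gb))$, the normalized partition function and the free energy are
\begin{equation}
W_n:=P\prod_{i=1}^nX_{i,S_i},\qquad p(\gb):=\lim_{n\to\infty}\frac1nQ\log W_n\le0 .
\end{equation}
We also consider the {\sl moment Lyapunov exponents}
\begin{equation}
F_\theta(\gb):=\lim_{n\to\infty}\frac1n\log QW_n^\theta,\qquad\theta>0 .
\end{equation}
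The results are expressed through the variance of $X_{1,0}$ and the associated length scale,
\begin{equation}\label{defL}
\sigma^2=\sigma^2(\gb):=e^{\gl(2\gb)-2\gl(\gb)}-1,\qquad L=L(\gb):=e^{\pi/\sigma^2(\gb)} .
\end{equation}
Note that $\sigma^2\sim\gb^2$ as $\gb\to0$.

\subsection{Very strong disorder in dimension two}

The inequality $p(\gb)<0$, known as {\sl very strong disorder}, corresponds to localization of the endpoint of the polymer \cite{CSY}. It holds for all $\gb>0$ in dimension $1+1$ by a theorem of Comets and Vargas \cite{CV}. Lacoin \cite{L} proved that it also does in dimension $1+2$, where he obtained for small $\gb$
\[
-\exp(-c\gb^{-2})\le p(\gb)\le-\exp(-C\gb^{-4}).
\]
Nakashima \cite{N} lowered the power $4$ to $2+\gep$. Berger and Lacoin \cite{BL} then showed that
\begin{equation}\label{BL}
\lim_{\gb\to0}\gb^2\log|p(\gb)|=-\pi .
\end{equation}
The best estimate so far is
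\begin{equation}\label{BN}
-C\,e^{-\pi/\sigma^2(\gb)}\le p(\gb)\le-c\,e^{-\pi/\sigma^2(\gb)} .
\end{equation}
Its upper half is due to Berger, Caravenna and Turchi \cite{BCT}, and its lower half to Berger and Nakajima \cite{BN}. Both \eqref{BL} and \eqref{BN} were proved for environments with exponential moments on both sides.

Berger and Nakajima also proved that $F_2(\gb)\sim16e^{-\pi}/L$, and found the order of magnitude of $F_\theta$ for $\theta\le2$. For $\theta>2$ they left the order of magnitude open. They conjectured that $Lp(\gb)$ has a negative limit \cite[Conjecture 1]{BN}, and that $LF_\theta(\gb)$ has a limit, of the sign of $\theta-1$, for every $\theta>0$ \cite[Conjecture 2]{BN}. In a Gaussian environment, one-sided comparisons between $F_\theta$ and $F_2$ have since been found by Liu and Xie \cite{LX}.

\subsection{Presentation of the results}

We prove both conjectures, with a relative error that is a negative power of $L$.

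\begin{theorem}\label{th:free}
There is a constant $\cc\in(0,8e^{-\pi}]$ with the following property. For every environment satisfying \eqref{hyp}, there exists $a>0$ such that
\begin{equation}
p(\gb)=-\cc\,e^{-\pi/\sigma^2(\gb)}\Big(1+O\big(e^{-a/\gb^2}\big)\Big)\qquad\text{as }\gb\to0 .
\end{equation}
\end{theorem}

To all orders in $\gb$, the law of the environment thus enters $\log|p(\gb)|$ only through $\sigma^2(\gb)$. In the Gaussian case, for instance, the expansion begins with
\[
p(\gb)=-\cc\,e^{\pi/2}\,e^{-\pi/\gb^2}\Big(1-\frac{\pi}{12}\gb^2+O(\gb^4)\Big).
\]

\begin{theorem}\label{th:mom}
There is a convex function $\Lambda:(0,\infty)\to\R$, negative on $(0,1)$ and positive on $(1,\infty)$, with the following property. For every $\theta>0$ there exists $a>0$ such that, for every environment satisfying \eqref{hyp},
\begin{equation}
F_\theta(\gb)=e^{-\pi/\sigma^2(\gb)}\Big(\Lambda(\theta)+O\big(e^{-a/\gb^2}\big)\Big)\qquad\text{as }\gb\to0 .
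\end{equation}
Moreover $\cc=-\lim_{\theta\to0}\Lambda(\theta)/\theta$.
\end{theorem}

The constants have a description in the continuum. Let $\gb\to0$ along the values for which $L$ is an integer. This sequence lies in the critical window of Caravenna, Sun and Zygouras, with parameter $\vartheta=\gamma_{\rm Euler}+\log16-\pi$. By \cite{CSZ}, the field of point-to-plane partition functions of length $TL$, with space rescaled by $\sqrt L$, converges in law for the vague topology to a random measure $\mathscr Z_T(\mathrm dz)$ with mean $\mathrm dz$. This measure is a marginal of the {\sl critical Stochastic Heat Flow}. Set $\mathscr W_T:=\pi^{-1}\int e^{-|z|^2}\mathscr Z_T(\mathrm dz)$.

\begin{theorem}\label{th:shf}
For every $\theta>0$, as the integer $T$ tends to infinity,
\begin{equation}
\log\mathbb E\,\mathscr W_T^\theta=T\Lambda(\theta)+O(\log T),\qquad
\frac1T\,\mathbb E\log\mathscr W_T\longrightarrow-\cc .
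\end{equation}
\end{theorem}

\begin{rem}\rm
The convergence theorem of \cite{CSZ} is used only for Theorem \ref{th:shf}, and \eqref{BN} is not used at all. To see that $\cc\ne0$ we need only the Gaussian case of \eqref{BL}.
\end{rem}

\begin{rem}\rm
We do not obtain a closed formula for $\cc$, nor the growth of $\Lambda$ at infinity, and we make no attempt to optimize $a$. The form of the error cannot be improved in Theorem \ref{th:mom}, since for $\theta=2$ it is exactly of order $L^{-1}\log L$ \cite[Theorem 1.3]{BN}.
\end{rem}

\subsection{Organization of the paper}

The idea is to compare two polymers, with different temperatures and different environments, after measuring time in units of their respective scales $L$ and $L'$. A hybrid polymer uses the first environment before some time and the second one afterwards, and we move this time slowly across the system. Every move is estimated conditionally on the environment outside a bounded time window. The errors therefore add up linearly in time, although the moments grow exponentially, and we can reach systems of length $L^{1+a}$.

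Lindeberg replacements were applied to the critical window in \cite{CSZ}. Replacing one thin time strip after another is the method of Tsai \cite{T}. Those works concern convergence on a bounded rescaled time interval, whereas we need a polynomial rate on a polynomially long one.

Section \ref{sec:warm} relates $p(\gb)$ to fractional moments in finite volume, by means of an entropy inequality. In Section \ref{sec:main} we state the comparison and deduce the three theorems. The rest of the paper proves the comparison. Section \ref{sec:bridge} bounds the moments of bridges, Section \ref{sec:cg} builds a coarse graining common to the two models, Section \ref{sec:cov} matches the covariances, and Section \ref{sec:comp} carries out the replacement.

Throughout, $\gb$ is small and $\|\cdot\|_h$ is the norm of $L^h(Q)$. The constants $c,C$ may depend on the law of $\go$ and on the fixed parameters $h,\gd,\Theta$, but never on $\gb$.

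\section{Preliminary computations}\label{sec:warm}

\subsection{Fractional moments in finite volume}

Let $(B_t)_{t\ge-1}$ be the planar Brownian motion with $B_{-1}=0$ and transition density
\[
g_t(z):=\frac1{\pi t}e^{-|z|^2/t}.
\]
Its law and expectation are $\bP$ and $\bE$. For $t\ge0$ let $n_t:=\lfloor tL\rfloor$. For $z\in\R^2$ let $[z]_t$ be a point nearest to $z\sqrt L$ among the $x\in\Z^2$ with $x_1+x_2\equiv n_t$ modulo $2$. The level sets of $z\mapsto[z]_t$ have area $2/L$. For an integer $T\ge1$ define
\begin{equation}\label{defZ}
Z_T:=\sum_{x}\varphi(x)\,P_x\prod_{i=1}^{n_T}X_{i,S_i},\qquad\varphi(x):=\bP([B_0]_0=x).
\end{equation}
We often use that a nonnegative variable $Z$ of mean one satisfies
\begin{equation}\label{holder}
QZ^\theta\ge1/QZ^2\qquad\text{for all }\theta>0 .
\end{equation}
For $\theta\ge1$ this is clear. For $\theta<1$, H\"older's inequality gives $1\le QZ^\theta\,(QZ^2)^{1-\theta}$.

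\begin{lemma}\label{lem:size}
Fix $\Theta\ge2$. For small $\gb$, for $1/L\le\theta\le\Theta$ and for $1\le T\le L$,
\[
\big|\log QZ_T^\theta-TLF_\theta(\gb)\big|\le C\log L .
\]
\end{lemma}

\begin{proof}
We argue as in \cite{CV}. Split $W_n=\sum_xW_n(x)$ according to the $(n+1)^2$ possible endpoints, and set $a_n=QW_n^\theta$ and $b_n=\sum_xQW_n(x)^\theta$. If $\theta\le1$, the Markov property and the concavity and subadditivity of $y\mapsto y^\theta$ give
\begin{equation}\label{subadd}
a_na_m\le a_{n+m}\le b_na_m,\qquad b_n\le(n+1)^{2(1-\theta)}a_n .
\end{equation}
If $\theta\ge1$, the three inequalities are reversed. In both cases $F_\theta$ exists and
\[
|\log a_n-nF_\theta|\le2|\theta-1|\log(n+1).
\]
Taking $n=1$ shows that $|F_\theta|\le C$. By the same properties of $y^\theta$, the ratio $QZ_T^\theta/a_{n_T}$ lies between $1$ and $\sum_x\varphi(x)^\theta$. This sum is at most $CL/\theta$ if $\theta\le1$, and at least $(c/L)^\theta$ if $\theta\ge1$.
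\end{proof}

\subsection{From fractional moments to the logarithm}

Call {\sl partition function} any average of $\prod_{i\in\Gamma}X_i$ over a random finite set $\Gamma\subset\N\times\Z^2$ independent of $\go$. Call it {\sl finite} if only finitely many sites are involved. In that case $\log Z$ is a convex Lipschitz function of $\go$.

Chen \cite[Theorem 1]{C} proved that for such a function $\Phi$ of a Gaussian vector, the map $\theta\mapsto\theta^{-1}\log Qe^{\theta\Phi}$, with value $Q\Phi$ at $0$, is convex on $\R$. For $\Phi=\log Z$ this map vanishes at $\theta=1$. As Liu and Xie \cite{LX} observed, it follows that {\sl in a Gaussian environment}
\begin{equation}\label{chen}
QZ^{-1}\le QZ^2,\qquad Q\log Z\ge-\tfrac12\log QZ^2 .
\end{equation}
Any partition function is the limit of its conditional expectations given finitely many sites, which are finite partition functions. By Fatou's lemma, the first bound therefore holds without finiteness.

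For general environments we use the following substitute. Its proof combines a site by site coupling, in the spirit of Marton \cite{M}, with a differential inequality of Herbst type.

\begin{proposition}\label{prop:ent}
There are $\alpha,\gb_0,C>0$, depending only on the law of $\go$, such that for $\gb\le\gb_0$, for every finite partition function $Z$ and for $0<\theta\le1$,
\begin{equation}\label{ent}
0\le\frac1\theta\log QZ^\theta-Q\log Z\le C\theta^\alpha\log QZ^2 .
\end{equation}
\end{proposition}

We begin with one site. In the next lemma $Q$ denotes the law of $\go_{1,0}$ on $\R$.

\begin{lemma}\label{lem:one}
Let $\gb\le\gb_0$. Let $f>0$ be a $C^2$ function on $\R$ with $Qf=1$, $f'\ge0$ and $0\le f''\le2\gb f'$. There is a coupling of $\go\sim Q$ and $\tilde\go\sim fQ$ such that
\[
\mathbb E\Big[\frac{f'}{f}(\tilde\go)\,(\tilde\go-\go)\Big]\le C\,Q[f\log f].
\]
\end{lemma}

\begin{proof}
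Let $s=f'(0)$. The hypothesis gives $se^{-2\gb x_-}\le f'(x)\le se^{2\gb x_+}$. If $s=0$ then $f\equiv1$, so assume $s>0$. For all $x,y$,
\[
s|x-y|e^{-2\gb(|x|+|y|)}\le|f(x)-f(y)|\le s|x-y|e^{2\gb(x_++y_+)} .
\]
Integrating the upper bound in $y$, and the lower bound in both variables, we get
\begin{equation}\label{fbounds}
|f(x)-1|\le Cs(1+|x|)e^{2\gb x_+},\qquad t:=Q(1-f)_+=\tfrac12Q|f-1|\ge cs .
\end{equation}
Given $\tilde\go$, set $\go=\tilde\go$ with probability $\min(1,1/f(\tilde\go))$. Otherwise draw $\go$ from the law $t^{-1}(1-f)_+Q$. Then $\go$ has law $Q$. By \eqref{fbounds} and \eqref{hyp}, the mean $m$ of $t^{-1}(1-f)_+Q$ satisfies $|m|\le C$. Since $f'/f\le f'$ where $f>1$, the expectation in the statement equals
\[
\int(f-1)_+\frac{f'}f\,(x-m)\dd Q(x)\le Cs^2\int(1+|x|)^2e^{4\gb x_+}\dd Q(x)\le Cs^2 .
\]
Finally, Pinsker's inequality gives $Q[f\log f]\ge2t^2\ge cs^2$.
\end{proof}

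\begin{proof}[Proof of Proposition \ref{prop:ent}]
For $0<\theta\le2$ let $D(\theta)$ be the middle term of \eqref{ent}. It is nonnegative by Jensen's inequality. Let $Q_\theta$ be the law with density $Z^\theta/QZ^\theta$, and $H(\theta)$ its entropy relative to $Q$. Then
\begin{equation}\label{HD}
H(\theta)=\theta^2D'(\theta),\qquad\theta\,(Q_\theta\log Z-Q\log Z)=H(\theta)+\theta D(\theta).
\end{equation}
Number the sites $1,2,\dots$ in any order. Under $Q_\theta$, the conditional density of $\go_i$ given $\go_{<i}$ is
\[
f_i(x)=\frac{Q[Z^\theta\mid\go_{<i},\,\go_i=x]}{Q[Z^\theta\mid\go_{<i}]},
\]
which makes sense for all real $x$. As a function of $\go_i$, $Z$ has the form $A+A'e^{\gb\go_i}$ with $A,A'\ge0$. With $\mu_i=A'e^{\gb\go_i}/Z\in[0,1]$, we have
\[
\partial_iZ^\theta=\theta\gb\mu_iZ^\theta,\qquad\partial_i^2Z^\theta=\gb\big(1+(\theta-1)\mu_i\big)\partial_iZ^\theta .
\]
Hence $f_i$ satisfies the hypotheses of Lemma \ref{lem:one}, and
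\begin{equation}\label{score}
Q_\theta[\theta\,\partial_i\log Z\mid\go_{\le i}]=\frac{f_i'}{f_i}(\go_i).
\end{equation}

Let $\tilde\go\sim Q_\theta$. Construct $\go_i$ from $\tilde\go_i$ as in Lemma \ref{lem:one}, using the function $f_i$ determined by $\tilde\go_{<i}$ and fresh independent randomness. Given $(\go_{<i},\tilde\go_{<i})$, the variable $\go_i$ has the law of $\go_{1,0}$. Thus $\go\sim Q$. We use the convexity of $\log Z$, then \eqref{score}, then Lemma \ref{lem:one} and the chain rule for entropy:
\begin{align*}
\theta\,\mathbb E[\log Z(\tilde\go)-\log Z(\go)]
&\le\sum_i\mathbb E\big[\theta\,\partial_i\log Z(\tilde\go)\,(\tilde\go_i-\go_i)\big]\\
&=\sum_i\mathbb E\Big[\frac{f_i'}{f_i}(\tilde\go_i)\,(\tilde\go_i-\go_i)\Big]\le C_1H(\theta).
\end{align*}
By \eqref{HD}, this implies $D(\theta)\le C_1\theta D'(\theta)$. So $\theta^{-\alpha}D(\theta)$ is nondecreasing on $(0,2]$ for $\alpha=1/C_1$. In particular $D(\theta)\le\theta^\alpha D(1)$ for $\theta\le1$, and
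\[
(2^\alpha-1)D(1)\le D(2)-D(1)=\tfrac12\log QZ^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{th:free}, \ref{th:mom} and \ref{th:shf}}\label{sec:main}

A prime marks the quantities of a second model, with a standard {\sl Gaussian} environment $\go'$ independent of $\go$. Its scale $L'$ can be given any value in $(1,\infty)$ by tuning $\gb'$. We keep the letter $Q$ for the joint law.

\begin{proposition}\label{prop:comp}
For every $\Theta\ge2$ there is $a\in(0,1)$ such that the following holds under \eqref{hyp}, for $\gb$ small enough. If $L\le L'\le L^2$, $1\le T\le L^a$ and $L^{-a}\le\theta\le\Theta$, then
\[
\big|\log QZ_T^\theta-\log Q(Z_T')^\theta\big|\le L^{-a}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th:free} and \ref{th:mom} from Proposition \ref{prop:comp}]
Take $T=\lfloor L^a\rfloor$ and apply Lemma \ref{lem:size} to both models. For $L'\in[L,L^2]$ and $\theta\in[L^{-a},\Theta]$ this gives
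\[
|LF_\theta-L'F'_\theta|\le CL^{-a}\log L .
\]
Any larger $L'$ is reached through Gaussian models with scales $L^2,L^4,L^8,\dots$, and the sum of the errors is again at most $CL^{-a}\log L$. By Cauchy's criterion, $L'F_\theta'$ has a limit $\Lambda(\theta)$ as $L'\to\infty$, for every $\theta>0$. For any environment we obtain
\begin{equation}\label{rate}
|LF_\theta(\gb)-\Lambda(\theta)|\le CL^{-a}\log L,\qquad L^{-a}\le\theta\le\Theta .
\end{equation}

Next apply Proposition \ref{prop:ent} to $W_n$, divide by $n$ and let $n\to\infty$. Since $LF_2$ is bounded,
\begin{equation}\label{smalltheta}
0\le\theta^{-1}LF_\theta(\gb)-Lp(\gb)\le C\theta^\alpha,\qquad0<\theta\le1 .
\end{equation}
Subtracting these bounds for two values $\tilde\theta<\theta$ and letting $\gb\to0$ gives $|\Lambda(\theta)/\theta-\Lambda(\tilde\theta)/\tilde\theta|\le C\theta^\alpha$. Therefore $\cc:=-\lim_{\theta\to0}\Lambda(\theta)/\theta$ exists, and $|\Lambda(\theta)/\theta+\cc|\le C\theta^\alpha$. The choice $\theta=L^{-a/2}$ in \eqref{rate} and \eqref{smalltheta} now yields
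\begin{equation}\label{final}
|Lp(\gb)+\cc|\le CL^{-a\alpha/2}+CL^{-a/2}\log L .
\end{equation}

In particular $\cc\ge0$. If $\cc$ were zero, we would have $|p(\gb)|\le L^{-1-c}$ in the Gaussian case, which contradicts \eqref{BL}. So $\cc>0$. The second bound in \eqref{chen} gives $\cc\le\Lambda(2)/2$, and $\Lambda(2)=16e^{-\pi}$ by \cite[Theorem 1.3]{BN}.

The function $\Lambda$ is a limit of convex functions, it vanishes at $1$, and it is negative near $0$. Its sign is therefore as stated. Since $\log L\sim\pi/\gb^2$, \eqref{final} and \eqref{rate} are the required estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:shf}]
Take a Gaussian environment. Chaining Proposition \ref{prop:comp} as above shows that $\log QZ_T^\theta$ has a finite limit $\Lambda_T(\theta)$ as $\gb\to0$, and that
\begin{equation}\label{chain}
|\log QZ_T^\theta-\Lambda_T(\theta)|\le CL^{-a}\qquad\text{if }T\le L^a,\quad L^{-a}\le\theta\le\Theta .
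\end{equation}
By \cite{CSZ}, $Z_T$ converges in law to $\mathscr W_T$ along integer $L$; the tails of $g_1$ are controlled by the first moment. All moments of $Z_T$ stay bounded, so $\Lambda_T(\theta)=\log\mathbb E\,\mathscr W_T^\theta$. The first claim follows from \eqref{chain}, Lemma \ref{lem:size} and \eqref{rate}, with $L=T^{1/a}$.

Apply \eqref{ent} to finite approximations of $Z_T$, pass to the limit, and let $\gb\to0$. For $0<\tilde\theta<\theta\le1$ we get
\[
0\le\Lambda_T(\theta)/\theta-\Lambda_T(\tilde\theta)/\tilde\theta\le C\theta^\alpha\Lambda_T(2).
\]
As $\tilde\theta\to0$, the ratio $\Lambda_T(\tilde\theta)/\tilde\theta$ tends to $\mathbb E\log\mathscr W_T$. Divide by $T$, let $T\to\infty$, and then let $\theta\to0$.
\end{proof}

\section{Moment bounds for bridges}\label{sec:bridge}

When $q_n(y)>0$, set $W_n^{\rm br}(y):=P\big[\prod_{i=1}^nX_{i,S_i}\,\big|\,S_n=y\big]$.

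\begin{proposition}\label{prop:bridge}
Fix an integer $h\ge3$ and $\gd\in(0,1/2)$. For small $\gb$, for $1\le n\le5L$ and for $|y|\le n/\log L$ with $q_n(y)>0$,
\[
QW_n^h\le CL^{\gd},\qquad QW_n^{\rm br}(y)^h\le CL^{2\gd}.
\]
\end{proposition}

We expand over the collisions of $h$ walks, as is usual for such moments; see \cite{GQT,CSZ,CZ}. Since both endpoints are fixed and a slope is allowed, we give a direct proof. It sums the expansion with the help of a supersolution.

\subsection{The collision expansion}

In the coordinates $x_1\pm x_2$, the walk consists of two independent $\pm1$ walks. Bias them so that the mean step is $y/n$, and call the new law $\tilde P$. This does not change the bridge. The standard estimates on binomial laws give
\begin{gather}
\tilde P(S_n=y)\ge\frac cn,\qquad\tilde P(S_k=x)\le\frac Ck\,e^{-c|x-ky/n|^2/k},\label{binom}\\
u_k:=\tilde P^{\otimes2}\big(S^{(1)}_k=S^{(2)}_k\big)\le\frac1{\pi k}\Big(1+\frac Ck+\frac C{\log L}\Big).\label{uk}
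\end{gather}
For \eqref{uk}, recall that two $\pm1$ walks with mean step $m\in[-1/2,1/2]$ meet at time $k$ with probability $(\pi k(1-m^2))^{-1/2}(1+O(1/k))$.

Let $\bS_k\in(\Z^2)^h$ be the position of $h$ independent biased walks, with law $\tilde P_\bx$ when $\bS_0=\bx$. Averaging their weights over $\go$ gives $\prod_k(1+G(\bS_k))$, where
\begin{equation}\label{replica}
1+G(\bx)=\prod_{z\in\Z^2}e^{\gl(m_z\gb)-m_z\gl(\gb)},\qquad m_z=\#\{i:x_i=z\}.
\end{equation}
For a pair $I=\{i<j\}$ put $Y^I(\bx)=x_i-x_j$ and $Y^I_k=Y^I(\bS_k)$. Let $\mathcal D$ be the set where some $Y^I$ vanishes. The function $G$ is zero outside $\mathcal D$, and equals $\sigma^2$ when exactly one pair coincides. So for every $I$,
\begin{equation}\label{Gbound}
0\le G\le\sigma^2\ind_{\{Y^I=0\}}+C\sigma^2\sum_{J\ne I}\ind_{\{Y^J=0\}} .
\end{equation}
For $M\ge1$ define
\[
\kappa(k):=e^{1-|1-k/M|},\qquad\cK f(\bx):=\sum_{k\ge1}\kappa(k)\,\tilde P_\bx\big[G(\bS_k)f(\bS_k)\big].
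\]
We have $\kappa(k)=e^{k/M}$ for $k\le M$, and $e^{-k/M}\le\kappa(k)\le e^{2-k/M}$ for all $k$.

\begin{lemma}\label{lem:super}
There is $C_2\ge1$ such that $\sum_{m\ge0}\cK^m1(\bx)\le CM^\gd$ for all $\bx$ and all $1\le M\le L/C_2$.
\end{lemma}

\begin{proof}
Write $\langle b\rangle=(1+|b|^2)^{1/2}$. Let $\rho(\bx)$ be the second smallest of the $\binom h2$ numbers $|Y^I(\bx)|$, counted with multiplicity. Put
\[
v(r):=1+(M/r)^\gd,\qquad V(\bx):=v\big(1+\rho(\bx)^2\big).
\]
We shall prove that
\begin{equation}\label{super}
\cK V\le C\sigma^2M^\gd\quad\text{everywhere},\qquad\cK V\le(1-\sigma^2)V\quad\text{on }\mathcal D .
\end{equation}
This is enough. Indeed $V\ge1$ and $\cK f$ depends only on the values of $f$ on $\mathcal D$, so that $\cK^m1\le C\sigma^2(1-\sigma^2)^{m-1}M^\gd$ for $m\ge1$.

For distinct pairs $I,J$, \eqref{binom} gives
\begin{equation}\label{twopairs}
\tilde P_\bx(Y_k^I=0,\ Y_k^J=b)\le Ck^{-2}\exp\big(-c(|Y^I_0|^2+|b-Y_0^J|^2)/k\big).
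\end{equation}
If $I\cap J=\emptyset$ this follows from independence. Otherwise, sum over the position of the common walk. We also have, uniformly in $b_0$,
\begin{equation}\label{gausssum}
\sum_be^{-c|b-b_0|^2/k}\langle b\rangle^{-s}\le Ck^{1-s/2},\qquad0\le s\le1 .
\end{equation}
When $Y^I=0$, we have $V=\max_{J\ne I}v(\langle Y^J\rangle^2)$. Hence
\begin{equation}\label{onestep}
\tilde P_\bx\big[V(\bS_k);\,Y^I_k=0\big]\le Ck^{-1}e^{-c|Y_0^I|^2/k}\,v(k).
\end{equation}
Moreover, for every $r\ge1$,
\begin{equation}\label{timesum}
\sum_{k\ge1}\kappa(k)k^{-1}e^{-cr/k}v(k)\le C\big(1+\log_+(M/r)+(M/r)^\gd\big)\le Cv(r).
\end{equation}
With $r=1$, these two bounds and \eqref{Gbound} prove the first half of \eqref{super}.

Now suppose that $Y^I(\bx)=0$, and let $r=1+\rho(\bx)^2$. Then $V(\bx)=v(r)$, and $\langle Y_0^J\rangle\ge\sqrt r$ for $J\ne I$. Insert \eqref{Gbound} in $\cK V(\bx)$. By \eqref{onestep} and \eqref{timesum}, the terms with $J\ne I$ contribute at most $C\sigma^2v(r)$. So do the terms with the pair $I$ and $k\ge r$.

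It remains to treat the pair $I$ with $k<r$. Let $J\ne I$ and $d=|b-Y^J_0|$. Since $\sqrt r\le\langle b\rangle+d$ and $2\gd\le1$,
\[
\frac{\big(v(\langle b\rangle^2)-v(r)\big)_+}{v(r)}\le\Big(\frac{\sqrt r}{\langle b\rangle}-1\Big)_+\le\frac d{\langle b\rangle}\le\frac d{\sqrt r}\Big(1+\frac d{\langle b\rangle}\Big).
\]
Summing against \eqref{twopairs} and using \eqref{gausssum}, we find
\[
\tilde P_\bx\big[V(\bS_k);\,Y^I_k=0\big]\le v(r)\big(u_k+C(kr)^{-1/2}\big).
\]
We have $\sum_{k<r}(kr)^{-1/2}\le2$. For $M\le L$, \eqref{uk} gives $\sum_k\kappa(k)u_k\le\pi^{-1}\log M+C$. Since $\sigma^2\log L=\pi$, we conclude that
\[
\cK V(\bx)\le\sigma^2\Big(\frac{\log M}\pi+C\Big)V(\bx)=\Big(1-\sigma^2\Big[\frac1\pi\log\frac LM-C\Big]\Big)V(\bx).
\]
The square bracket is at least $1$ if $C_2$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bridge}}

For $W_n$, use unbiased walks and $M=L/C_2$. Expanding $\prod_k(1+G(\bS_k))$ and using $\kappa(k)\ge e^{-k/M}$, we get
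\[
QW_n^h\le e^{n/M}\sum_m\cK^m1(\mathbf 0)\le CL^\gd .
\]

For the bridge, let $\mathbf y=(y,\dots,y)$. The factor at time $n$ is bounded, so by \eqref{binom},
\begin{equation}\label{expand}
QW_n^{\rm br}(y)^h\le Cn^h\sum_{m\ge0}\ \sum_{0<k_1<\dots<k_m<n}\tilde P_{\mathbf 0}\Big[\prod_{i=1}^mG(\bS_{k_i});\,\bS_n=\mathbf y\Big].
\end{equation}
The times $k_i$ cut $[0,n]$ into $m+1$ gaps. For $j\ge0$, consider the terms whose longest gap has length in $(2^{j-1},2^j]$, and single out the first gap of maximal length. Take $M=\min(2^j,L/C_2)$.

The product of $\kappa$ over the other gaps is at least $c\,e^{n/2^j}$. Indeed, if $M=2^j$, all gaps are at most $M$ and the product is at least $e^{n/M-1}$. If $M<2^j$, the product is at least $e^{-5C_2}$, while $n/2^j\le5C_2$. We may therefore insert this product at the price of a factor $Ce^{-n/2^j}$.

Bound the transition probability of $\bS$ across the chosen gap by $C2^{-jh}$. The sums on its two sides then factorize. The left one is at most $\sum_m\cK^m1(\mathbf 0)$. The right one is at most the same series at $\mathbf y$ for the reversed walks, which have the opposite bias. By Lemma \ref{lem:super}, the right side of \eqref{expand} is at most
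\[
Cn^hL^{2\gd}\sum_{j\ge0}2^{-jh}e^{-n/2^j}\le CL^{2\gd}.
\]
This proves the proposition. \qed

\section{A common coarse graining}\label{sec:cg}

From now on $L\le L'\le L^2$. Let $a_0>0$ be a small absolute constant, and set
\[
\eta:=1/\lfloor L^{a_0}\rfloor,\qquad K:=\eta^{-10},\qquad\bbT:=K^{-1}\Z\cap[-1,\infty).
\]
The same $K$ is used for both models, and we assume $T\le K^{1/4}$. We write $K^{o(1)}$ for a bound that is at most $K^\gd$ for small $\gb$, for each fixed $\gd>0$, uniformly in the other variables. We write $K^{O(1)}$ for a bound $CK^{m}$ where $m$ is an absolute constant independent of $a_0$. Everything in this section applies to the primed model as well.

Stirling's formula gives $q_n(x)=2g_n(x)\exp(O(n^{-1}+|x|^4n^{-3}))$ when $|x|\le n/4$ and $x$ has the parity of $n$. Hence, for $0\le s<t$ in $\bbT$ with $t-s\le4$, and for $|w-z|\le8K^2$,
\begin{equation}\label{lclt}
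\frac L2\,q_{n_t-n_s}([w]_t-[z]_s)=g_{t-s}(w-z)\Big(1+O\big(K^{O(1)}L^{-1/2}\big)\Big).
\end{equation}
We take $a_0$ so small that this relative error is at most $K^{-4}$.

The $k$-th {\sl strip} is the interval $(s,t]=(\frac{k-1}K,\frac kK]$. If $1\le k\le TK$ and $|w-z|\le K$, define
\begin{equation}\label{defU}
U_k(z,w):=P_{[z]_s}\Big[\prod_{i=1}^{n_t-n_s}X_{n_s+i,S_i}\,\Big|\,S_{n_t-n_s}=[w]_t\Big].
\end{equation}
In all other cases set $U_k(z,w):=1$. The fields $U_k$ are independent and have mean one. Under the sign $\bE$, the symbol $U_k$ stands for $U_k(B_{(k-1)/K},B_{k/K})$.

\begin{lemma}\label{lem:skel}
Fix $h$. For $0\le s<t\le T$ in $\bbT$ with $t-s\le4$, and for all $z,w\in\R^2$,
\[
\Big\|\bE\Big[\prod_{sK<k\le tK}U_k\,\Big|\,B_s=z,\ B_t=w\Big]\Big\|_h\le K^{o(1)} .
\]
\end{lemma}

\begin{proof}
We may take $h\ge3$ to be an integer. For a single strip the bound is Proposition \ref{prop:bridge}.

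In general, let $d=(w-z)/(K(t-s))$ be the mean increment of the Brownian bridge over a strip. Let $E$ be the event that all these increments are within distance $K$ of $d$. Its complement has probability at most $e^{-cK^3}$. By Minkowski's inequality and the independence of the strips, the complement contributes at most $e^{-cK^3}K^{4K}\le1$ to the norm. If $|d|>2K$, all the $U_k$ equal $1$ on $E$, and we are done.

If $|d|\le2K$, all increments are at most $3K$ on $E$. Write the $h$-th moment of the contribution of $E$ as an integral over $h$ paths. Replace by the right side of \eqref{defU} those $U_k$ that were set to $1$. This can only increase the moment, by \eqref{replica}, since $\gl(m\gb)-m\gl(\gb)$ is nondecreasing in the integer $m\ge0$. By \eqref{lclt}, the contribution of $E$ is then at most twice the partition function of the random walk bridge from $(n_s,[z]_s)$ to $(n_t,[w]_t)$. The slope of this bridge is $O(K^2L^{-1/2})$, so Proposition \ref{prop:bridge} applies.
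\end{proof}

\begin{rem}\label{rem:runs}\rm
The same bound holds for $s<t$ in $\bbT$ with $t-s\le4$ and a product made of a bounded number of runs, each consisting only of factors $U_k$, only of factors $U_k'$, or only of ones. One may also condition on $B$ at two more times of $\bbT\cap[s,t]$. To see this, condition further on $B$ at the ends of the runs, and use independence and Minkowski's inequality. In the same way, by cutting at the integer times, the $\bE$-expectation of such a product over all strips has $L^h$ norm at most $K^T$.
\end{rem}

\begin{lemma}\label{lem:walk}
Let $\cZ:=\bE\prod_kU_k$. For $K^{-1/4}\le\theta\le\Theta$ we have $|\log Q\cZ^\theta-\log QZ_T^\theta|\le K^{-1}$.
\end{lemma}

\begin{proof}
Decompose $Z_T$ according to the positions of the walk at the times $n_{k/K}$, and spread each position uniformly over its cell of area $2/L$. Then both $Z_T$ and $\cZ$ are integrals over sequences $(z_0,\dots,z_{TK})$. On the set where $|z_k-z_{k-1}|\le K$ for all $k$, the ratio of the integrands is $1+O(K^{-2})$, by \eqref{lclt}.

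Let $Z$ be either $Z_T$ or $\cZ$, and let $R\le Z$ be the contribution of the other sequences. Gaussian tail bounds give $QR\le e^{-cK^3}$. The difference $QZ^\theta-Q(Z-R)^\theta$ is at most $(QR)^\theta$ if $\theta\le1$, and at most $\theta(QR)^{1/2}(QZ^{2\theta-1})^{1/2}$ if $\theta>1$.

For each fixed $h$ we have $\|Z\|_h\le L^T$. For $\cZ$ this is Remark \ref{rem:runs}. For $Z_T$ it follows from Proposition \ref{prop:bridge} and the submultiplicativity of $QW_n^h$ noted after \eqref{subadd}. The difference is thus at most $e^{-K^2}$, whereas $QZ^\theta\ge L^{-2T}$ by \eqref{holder}.
\end{proof}

\section{Matching the covariances}\label{sec:cov}

Set $\ell:=3\sqrt{K^{-1}\log K}$. The next lemma is where the exact form of \eqref{defL} matters. It makes quantitative the renewal computation of the second moment, for which we refer to \cite{BC,CSZd}.

\begin{lemma}\label{lem:cov}
If $a_0$ is small enough, the following holds for small $\gb$. Suppose that $|w-z|$ and $|\tilde w-\tilde z|$ are at most $\ell$, and that $|z-\tilde z|$ and $|w-\tilde w|$ are at least $K^{-2}$. Then for $1\le k\le TK$,
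\[
\big|\cov\big(U_k(z,w),U_k(\tilde z,\tilde w)\big)-\cov\big(U'_k(z,w),U'_k(\tilde z,\tilde w)\big)\big|\le K^{-2}.
\]
\end{lemma}

\begin{proof}
{\sl Step 1: the renewal measure.} For $m\ge1$ and $p\in\R^2$ let
\[
e_m(p):=\sum_uq_m(u)^2e^{ip\cdot u}-\frac1{\pi m}e^{-m|p|^2/8}.
\]
The subtracted term is $2\int g_m(u)^2e^{ip\cdot u}\dd u$. On the sites with the parity of $m$, the local limit theorem gives $|q_m-2g_m|\le Cm^{-2}$. Comparing the sum with the integral, we get the first of the bounds
\begin{equation}\label{em}
|e_m(p)|\le C\big(m^{-3/2}+|p|/m\big),\qquad|e_m(p)-e_m(0)|\le C|p|m^{-1/2}.
\end{equation}
The second follows from $|e^{ip\cdot u}-1|\le|p||u|$.

Let $c_0=\sum_me_m(0)$, and fix $\gamma\ge1$ with $\pi^{-1}\log\gamma-c_0\ge2$. On $\Z\times\Z^2$ define
\[
\zeta(m,u):=e^{-\gamma m/L}q_m(u)^2\ind_{\{m\ge1\}},\qquad\tau:=\sigma^2\sum_{j\ge0}(\sigma^2\zeta)^{*j}.
\]
Let $\zeta_L$ and $\tau_L$ be the measures on $\R\times\R^2$ that put these masses at the points $(m/L,u/\sqrt L)$. We compute the Fourier transform of $\zeta_L$ at $(r,p)$, for $|r|,|p|\le L^{1/5}$. With $\xi=\gamma-ir+|p|^2/8$,
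\[
\hat\zeta_L(r,p)=-\frac1\pi\log\big(1-e^{-\xi/L}\big)+\sum_{m\ge1}e^{-(\gamma-ir)m/L}e_m\big(p/\sqrt L\big).
\]
Split the last sum at $m=L^{3/10}$. By \eqref{em} it equals $c_0+O(L^{-3/20})$. The first term is $\pi^{-1}\log(L/\xi)+O(|\xi|/L)$. Since $\sigma^{-2}=\pi^{-1}\log L$,
\begin{equation}\label{symbol}
\sigma^{-2}-\hat\zeta_L(r,p)=\pi^{-1}\log\xi-c_0+O(L^{-1/7}).
\end{equation}
The real part of the right side is at least $1$. At $(r,p)=0$, this shows that the series defining $\tau$ converges and has mass at most $1$. Moreover $\hat\tau_L=(\sigma^{-2}-\hat\zeta_L)^{-1}$. The main term of \eqref{symbol} is the same for both models, so
\begin{equation}\label{tauclose}
|\hat\tau_L-\hat\tau_{L'}|\le CL^{-1/7}\quad\text{if }|r|,|p|\le L^{1/5},\qquad|\hat\tau_L-\hat\tau_{L'}|\le2\quad\text{everywhere}.
\end{equation}

{\sl Step 2: the covariance as an integral against $\tau_L$.} Let $n=L/K+O(1)$ be the number of steps in the strip. Let $x,\tilde x,y,\tilde y$ be the lattice points corresponding to $z,\tilde z,w,\tilde w$. Note that $y\ne\tilde y$. Put
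\begin{align*}
\psi_1(m,u)&:=e^{-\gamma m/L}q_m(u-x)q_m(u-\tilde x)\ind_{\{m>0\}},\\
\psi_2(m,u)&:=e^{\gamma m/L}q_{n-m}(y-u)q_{n-m}(\tilde y-u)\ind_{\{m<n\}} .
\end{align*}
Expand the weight $\prod_i(1+\sigma^2\ind_{\{S^{(1)}_i=S^{(2)}_i\}})$ of two walks, and sum over the first and last collision points in each term. The exponential factors cancel, and we get
\begin{equation}\label{covexp}
q_n(y-x)q_n(\tilde y-\tilde x)\cov\big(U_k(z,w),U_k(\tilde z,\tilde w)\big)=\sum_{\mathbf j}\tau(\mathbf j)\sum_{\mathbf i}\psi_1(\mathbf i)\psi_2(\mathbf i+\mathbf j).
\end{equation}
The continuum counterparts of $\psi_1$ and $\psi_2$ are
\begin{align*}
\Psi_1(t,v)&:=e^{-\gamma t}g_t(v-z)g_t(v-\tilde z)\ind_{\{t>0\}},\\
\Psi_2(t,v)&:=e^{\gamma t}g_{1/K-t}(w-v)g_{1/K-t}(\tilde w-v)\ind_{\{t<1/K\}} .
\end{align*}
We have $|v-z|^2+|v-\tilde z|^2\ge K^{-4}/2$, and likewise for $w,\tilde w$. So these functions are smooth on $\R^3$. They and their derivatives up to order four, also in the parameters $z,\tilde z,w,\tilde w$, are bounded by $K^{O(1)}(1+|t|+|v-z|)^{-4}$. Therefore
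\[
\Psi(t,v):=\int\Psi_1(t_1,v_1)\Psi_2(t_1+t,v_1+v)\dd t_1\dd v_1
\]
satisfies $|\hat\Psi(r,p)|\le K^{O(1)}(1+|r|+|p|)^{-4}$. The function $\Psi$ is the same for both models.

At the sites $(m,u)$ for which $u-x$ has the parity of $m$, we have
\begin{equation}\label{psiapprox}
\big|\psi_i(m,u)-4L^{-2}\Psi_i(m/L,u/\sqrt L)\big|\le K^{O(1)}L^{-5/2},\qquad i=1,2 .
\end{equation}
Consider $i=1$. If $m\ge L^{9/10}$, the local limit theorem makes an error $O(m^{-3})$, and the rounding of $z,\tilde z$ an error $K^{O(1)}L^{-5/2}$. If $m<L^{9/10}$, both terms are at most $C\exp(-cL^{1/10}K^{-4})$. The case $i=2$ is the same, with $n-m$ in place of $m$.

Each of the functions compared in \eqref{psiapprox} has $\ell^1$ norm at most $C\log L\le K$. The rescaled lattice of admissible sites has covolume $2L^{-2}$ and mesh $O(L^{-1/2})$. A Riemann sum approximation thus gives, for $\mathbf j=(m,u)$ in the support of $\tau$,
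\[
\sum_{\mathbf i}\psi_1(\mathbf i)\psi_2(\mathbf i+\mathbf j)=8L^{-2}\Big(\Psi(m/L,u/\sqrt L)+O\big(K^{O(1)}L^{-1/2}\big)\Big).
\]
Insert this in \eqref{covexp} and use \eqref{lclt}. The mass of $\tau$ is at most $1$, and $g_{1/K}\ge K^{-9}$ on the ball of radius $\ell$. Hence
\[
\cov\big(U_k(z,w),U_k(\tilde z,\tilde w)\big)=\frac{2\int\Psi\dd\tau_L}{g_{1/K}(w-z)\,g_{1/K}(\tilde w-\tilde z)}+O\big(K^{O(1)}L^{-1/2}\big).
\]
The same formula holds for the primed model. By Fourier inversion and \eqref{tauclose}, the two covariances differ by at most $K^{O(1)}L^{-1/7}$. This is less than $K^{-2}$ if $a_0$ is small.
\end{proof}

\section{Proof of Proposition \ref{prop:comp}}\label{sec:comp}

\subsection{Replacement inside a window}

Let $s<t$ be in $\bbT$, with $1\le t-s\le4$. Let $\nu$ be any probability on $\R^2\times\R^2$. Under $\bE_\nu$, the pair $(B_s,B_t)$ has law $\nu$, and $B$ is a Brownian bridge in between. For $u\in\bbT\cap[s,t]$ define
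\begin{equation}\label{defY}
Y_u:=\bE_\nu\Big[\prod_{sK<k\le uK}U_k\prod_{uK<k\le tK}U_k'\Big],\qquad b:=\nu\big(|w-z|>\sqrt K\big).
\end{equation}
By Remark \ref{rem:runs}, $\|Y_u\|_h\le K^{o(1)}$ for every fixed $h$, uniformly in $\nu$.

\begin{lemma}\label{lem:lind}
Let $f$ be a $C^3$ function on $[0,\infty)$ whose first three derivatives are bounded by $1$. For small $\gb$, for every $\nu$ and for all $u,\tilde u\in\bbT\cap[s+\eta,t-\eta]$,
\[
|Qf(Y_u)-Qf(Y_{\tilde u})|\le K^{-1/3}+2b .
\]
\end{lemma}

\begin{proof}
Removing from $\nu$ the part where $|w-z|>\sqrt K$ changes $Y_u$ by $b$ in $L^1$. After normalizing what is left, and replacing $f$ by $f((1-b)\,\cdot)$, we may assume that $b=0$.

We change one strip $k$ at a time. Its ends lie in $[s+\eta,t-\eta]$, and we may assume $1\le k\le TK$. Let $\nu_k$ be the law of $\xi=(B_{(k-1)/K},B_{k/K})$. Given $(B_s,B_t)$, this pair is Gaussian, and the mean of its increment has norm at most $K^{-1/2}$. It follows that
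\begin{equation}\label{nuk}
\text{both marginals of $\nu_k$ have density at most }C/\eta,\qquad\nu_k(|w-z|>\ell)\le K^{-4}.
\end{equation}
Let $A(\xi)$ be the conditional expectation, given $\xi$, of the product of the weights of the other strips. It is independent of $(U_k,U_k')$, and $\|A(\xi)\|_4\le K^{o(1)}$ by Remark \ref{rem:runs}. We have $Y_{k/K}=Y^\circ+\Delta$ and $Y_{(k-1)/K}=Y^\circ+\Delta'$, where
\[
Y^\circ=\int A\dd\nu_k,\qquad\Delta=\int A\,(U_k-1)\dd\nu_k,\qquad\Delta'=\int A\,(U'_k-1)\dd\nu_k .
\]
Expand $f$ around $Y^\circ$. The first order terms have mean zero, so
\begin{equation}\label{taylor}
|Qf(Y_{k/K})-Qf(Y_{(k-1)/K})|\le\big|Q\big[f''(Y^\circ)(\Delta^2-\Delta'^2)\big]\big|+\|\Delta\|_4^3+\|\Delta'\|_4^3 .
\end{equation}
The first term on the right is at most
\[
K^{o(1)}\iint\big|\cov(U_k(\xi),U_k(\tilde\xi))-\cov(U'_k(\xi),U'_k(\tilde\xi))\big|\dd\nu_k(\xi)\dd\nu_k(\tilde\xi).
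\]
All the covariances are at most $K^{o(1)}$. By \eqref{nuk}, Lemma \ref{lem:cov} applies outside a set of measure $CK^{-4}/\eta$. The first term is thus at most $K^{-2+o(1)}$.

To bound $\|\Delta\|_4$ we use independence in space. Let $\ell_1=K^{-1/2}\log K$, which is much larger than $\ell$. For $|w-z|\le\ell$, let $\bar U(z,w)$ be the contribution to \eqref{defU} of the paths that stay within distance $\ell_1\sqrt L$ of $z\sqrt L$. Hoeffding's inequality for sampling without replacement gives $Q(U_k-\bar U)\le CLe^{-c(\log K)^2}$. Interpolating with $\|U_k\|_8\le K^{o(1)}$, we get $\|U_k-\bar U\|_4\le K^{-2}$. Tile the plane by squares $\square$ of side $\ell_1$, and put
\[
\Delta_\square:=\int_{\{z\in\square,\ |w-z|\le\ell\}}A\,(\bar U-Q\bar U)\dd\nu_k .
\]
Then $\|\Delta-\sum_\square\Delta_\square\|_4\le K^{-1}$, and $\|\Delta_\square\|_4\le K^{o(1)}\nu_k(z\in\square)$.

Sort the squares into $16$ classes according to their coordinates modulo $4$. Given $A$, the variables $\Delta_\square$ of one class are independent and centered. The Marcinkiewicz--Zygmund and Minkowski inequalities, followed by \eqref{nuk}, give
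\[
\Big\|\sum_\square\Delta_\square\Big\|_4^2\le C\sum_\square\|\Delta_\square\|_4^2\le K^{o(1)}\max_\square\nu_k(z\in\square)\le\frac{K^{o(1)}}{K\eta}.
\]
The same holds for $\Delta'$. As $K\eta=K^{9/10}$, the right side of \eqref{taylor} is at most $K^{-27/20+o(1)}$. We conclude by summing over at most $4K$ strips.
\end{proof}

\subsection{Moving the window across the system}

Let $\eta^{1/2}\le\theta\le\Theta$. For $s\le t$ in $\bbT$ define
\[
\cZ(s,t):=\bE\Big[\prod_{k\le sK}U_k\prod_{k>tK}U_k'\Big],\qquad\sm(s,t):=Q\cZ(s,t)^\theta .
\]
This polymer sees the first environment before $s$, the second after $t$, and no disorder in between. Note that $\cZ(T,T)=\cZ$ and $\cZ(0,0)=\cZ'$. Set $\gep:=K^{-1/(6\Theta+18)}$, so that $\gep\ge K^{-1/30}$. We are going to prove that
\begin{equation}\label{step}
\Big|\frac{\sm(j+1,j+1)}{\sm(j,j)}-1\Big|\le\gep^{1/3},\qquad j=0,\dots,T-1 .
\end{equation}

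\medskip
{\sl Step 1: conditioning.} Fix $j$, put $t=j+2$, and let
\begin{equation}\label{choices}
s\in\{j-1,\ j-1+\eta,\ \dots,\ j-\eta\}.
\end{equation}
Let $\cG_s$ be generated by the $U_k$ with $k\le sK$ and the $U'_k$ with $k>tK$. Let $\nu$ be the law of $(B_s,B_t)$ under the polymer measure whose partition function is $\cZ(s,t)$. It is $\cG_s$-measurable. With the notation \eqref{defY}, the Markov property gives
\[
\cZ(u,u)=\cZ(s,t)\,Y_u,\qquad u\in\bbT\cap[s,t].
\]
The strips between $s$ and $t$ are independent of $\cG_s$, so Lemma \ref{lem:lind} applies conditionally on $\cG_s$. Write
\[
\langle\!\langle\Phi\rangle\!\rangle:=\frac{Q[\cZ(s,t)^\theta\,\Phi]}{\sm(j,j)} .
\]
The left side of \eqref{step} is $|\langle\!\langle Y_{j+1}^\theta-Y_j^\theta\rangle\!\rangle|$. We claim that
\begin{equation}\label{twofacts}
\langle\!\langle1\rangle\!\rangle\le K^{o(1)},\qquad\langle\!\langle b\rangle\!\rangle\le K^{-1}.
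\end{equation}
The first bound holds because $Q[Y_j^\theta\mid\cG_s]\ge1/Q[Y_j^2\mid\cG_s]$, by \eqref{holder}. For the second, observe that
\[
Q[\cZ(s,t)\,b]=\bP\big(|B_t-B_s|>\sqrt K\big)\le e^{-K/3}.
\]
If $\theta\le1$, then $b\le b^\theta$, and Jensen's inequality gives $Q[\cZ(s,t)^\theta b]\le e^{-\theta K/3}$. If $\theta>1$, the Cauchy--Schwarz inequality and Remark \ref{rem:runs} give the bound $e^{-K/6}K^{CT}$. On the other hand $\sm(j,j)\ge K^{-2T}$ by \eqref{holder}. Since $T\le K^{1/4}$ and $\theta\ge K^{-1/20}$, \eqref{twofacts} follows.

\medskip
{\sl Step 2: smoothing the power.} Let $f(y)=y^\theta\chi(y)$, where $0\le\chi\le1$ is a smooth cutoff equal to $1$ on $[\gep,1/\gep]$ and to $0$ outside $[\gep/2,2/\gep]$. We can choose it so that the first three derivatives of $f$ are at most $C\gep^{-3-\Theta}=CK^{1/6}$. Moreover
\[
0\le y^\theta-f(y)\le\gep^\theta\ind_{\{y\le\gep\}}+\gep\,y^{\theta+1}.
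\]
Lemma \ref{lem:lind}, the moment bounds on $Y_u$ and \eqref{twofacts} now give
\begin{equation}\label{almost}
\big|\langle\!\langle Y_{j+1}^\theta-Y_j^\theta\rangle\!\rangle\big|\le K^{o(1)}\big(K^{-1/6}+\gep\big)+\gep^\theta\sum_{u\in\{j,j+1\}}\langle\!\langle\ind_{\{Y_u\le\gep\}}\rangle\!\rangle .
\end{equation}
If $\theta\ge1/2$, this is at most $K^{o(1)}\gep^{1/2}$, and \eqref{step} follows.

\medskip
{\sl Step 3: the lower tail, for $\theta<1/2$.} Under \eqref{hyp}, $Y_u$ need not have negative moments. We compare it with $Y_{s+\eta}$, which sees $\go$ only during a time $\eta$, and we choose $s$ so that this part is harmless.

Apply Lemma \ref{lem:lind} to a smooth function lying between $\ind_{[0,\gep]}$ and $\ind_{[0,2\gep]}$, with derivatives at most $C\gep^{-3}$. For $u\in\{j,j+1\}$ we get
\begin{equation}\label{transfer}
\langle\!\langle\ind_{\{Y_u\le\gep\}}\rangle\!\rangle\le\langle\!\langle\ind_{\{Y_{s+\eta}\le2\gep\}}\rangle\!\rangle+K^{-1/6+o(1)} .
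\end{equation}
Write $Y_{s+\eta}=RY'$, where
\[
R:=\frac{\cZ(s+\eta,t)}{\cZ(s,t)},\qquad Y':=\frac{\cZ(s+\eta,s+\eta)}{\cZ(s+\eta,t)} .
\]
If $Y_{s+\eta}\le2\gep$, then $Y'\le4\gep$ or $R<1/2$. Given $\cG_{s+\eta}$, the variable $Y'$ is a partition function in a Gaussian environment, with second moment at most $K^{o(1)}$. By \eqref{chen} and Markov's inequality,
\begin{equation}\label{gausspart}
\langle\!\langle\ind_{\{Y'\le4\gep\}}\rangle\!\rangle\le K^{o(1)}\gep .
\end{equation}

The function $r\mapsto1+\theta(r-1)-r^\theta$ is nonnegative, and it is at least $\theta/20$ on $[0,1/2]$. Since $Q[R\mid\cG_s]=1$,
\[
\sm(s,t)-\sm(s+\eta,t)=Q\big[\cZ(s,t)^\theta\big(1+\theta(R-1)-R^\theta\big)\big]\ge\frac\theta{20}\,Q\big[\cZ(s,t)^\theta;\,R<1/2\big].
\]
As $s$ runs over the $1/\eta$ values in \eqref{choices}, the left sides add up to at most $\sm(j-1,t)$. This is at most $K^{o(1)}\sm(j,j)$, by \eqref{twofacts} with $s=j-1$. So for one of these values of $s$,
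\begin{equation}\label{pigeon}
\langle\!\langle\ind_{\{R<1/2\}}\rangle\!\rangle\le K^{o(1)}\eta/\theta\le K^{o(1)}\eta^{1/2}\le K^{o(1)}\gep .
\end{equation}
With this choice of $s$, the bounds \eqref{almost}--\eqref{pigeon} prove \eqref{step}.

\medskip
{\sl Step 4: conclusion.} Suppose that $T\le\gep^{-1/6}$, which implies $T\le K^{1/4}$. Combining \eqref{step} for all $j$, and applying Lemma \ref{lem:walk} to both models, we obtain
\[
\big|\log QZ_T^\theta-\log Q(Z'_T)^\theta\big|\le2\gep^{1/6}+2K^{-1}\le\gep^{1/7}.
\]
Since $K\sim L^{10a_0}$, there is $a\in(0,1)$, depending only on $\Theta$, such that $\gep^{1/7}\le L^{-a}$ for large $L$. The conditions $T\le L^a$ and $\theta\ge L^{-a}$ then imply $T\le\gep^{-1/6}$ and $\theta\ge\eta^{1/2}$. Proposition \ref{prop:comp} is proved. \qed

\end{document}
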